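\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spann}{span}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lr}{lr}

\begin{document}
\title[Rank one is not a spectral invariant]
{Rank One Is Not a Spectral Invariant:
A Single Spectral Class Containing Every Rank}
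\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a weakly mixing rank-one automorphism whose spectral isomorphism class contains automorphisms of every rank, finite or infinite, and of every local rank in $[0,1]$. The class also contains an automorphism that is not loosely Bernoulli. This settles in the negative the question, raised in the 1980s, whether rank one is a spectral property. We stack long periodic runs with pairwise coprime periods and show that the spectrum does not depend on their order. The rank is then bounded from below by a coincidence count, phrased in terms of orbit spans like those that Hu, Xu and Zhang used for $L^1$-orbit multiplicity.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $S$ be an automorphism of a nonatomic standard probability space $(X,\mu)$, and let $Uf=f\circ S^{-1}$ be its Koopman operator on complex $L^2(X)$. Two automorphisms are \emph{spectrally isomorphic} if their Koopman operators are unitarily equivalent. A \emph{tower} $\tau$ with base $B$ and height $H$ is a family of disjoint sets $B,SB,\dots,S^{H-1}B$, called its levels. Write $[\tau]$ for the union of the levels and $E(\tau)$ for the linear span of their indicators. Call a sequence of towers $(\tau_l)$ \emph{fine} if
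\begin{equation}\label{eq:fine}
 \dist_{L^2}\bigl(f\one_{[\tau_l]},E(\tau_l)\bigr)\longrightarrow0
 \qquad\text{for every }f\in L^2(X).
\end{equation}
The \emph{rank} $\rk(S)$ is the least $m$ for which there are $m$ fine sequences whose $l$-th towers are disjoint and have total measure tending to $1$. Empty towers are allowed, and $\rk(S)=\infty$ when there is no such $m$. The \emph{local rank}, or covering number, is
\begin{equation}\label{eq:local-rank}
 \lr(S):=\sup\Bigl\{\limsup_{l\to\infty}\mu([\tau_l]):(\tau_l)\text{ is fine}\Bigr\}.
\end{equation}
Clearly $\rk(S)\ge1/\lr(S)$. See Ferenczi~\cite{Fe97} for a survey of these invariants.

Rank one implies simple spectrum~\cite{Ba}, and it has been asked since the 1980s whether rank one is itself a spectral property. Ferenczi and Lema\'nczyk~\cite{FL} proposed a negative answer, but their argument rested on the existence of a Gaussian--Kronecker automorphism of rank one. De la Rue~\cite{dlR} later proved that ergodic Gaussian automorphisms have local rank zero. In the other direction, Downarowicz, Kwiatkowski and Lacroix~\cite{DKL} showed that rank one is a spectral invariant within the class of Morse systems. Kanigowski and Lema\'nczyk~\cite[\S7]{KL} list the general question as open. We show that the answer is negative, and that one rank-one spectrum is compatible with all values of the rank and of the local rank.

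\begin{theorem}\label{thm:main}
There is a family $(S_\beta)_{\beta\in[0,1]}$ of weakly mixing, rigid, pairwise spectrally isomorphic automorphisms such that
\[
 \lr(S_\beta)=\beta
 \qquad\text{and}\qquad
 \rk(S_\beta)=\lceil1/\beta\rceil,
\]
where $\lceil1/0\rceil=\infty$. In particular, $S_1$ has rank one. Moreover, $S_0$ is not loosely Bernoulli.
\end{theorem}

Thus an automorphism with the spectrum of a rank-one system need not even be Kakutani equivalent to a system of finite rank (Corollary~\ref{cor:kakutani}).

Simple spectrum alone was known to impose little on the rank. Del Junco~\cite{dJ} showed that it does not imply rank one, Lema\'nczyk and Sikorski~\cite{LS} that it does not imply positive local rank, and Ferenczi~\cite{Fe85} that it does not imply the loosely Bernoulli property. Kwiatkowski and Lacroix~\cite{KwL} studied which pairs of multiplicity and rank occur. These results control the spectral multiplicity. For Theorem~\ref{thm:main} one must also make the maximal spectral types of different systems coincide.

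Our lower bound for the rank is phrased as a dimension count for orbit spans, a form taken from the argument by which Hu, Xu and Zhang~\cite{HXZ} proved that positive entropy forces infinite $L^1$-orbit multiplicity. They take more independent coordinates than there are generators and translate both over a F\o lner set. Malykhin's theorem~\cite{Mal} then shows that the span of the translated generators is too small to approximate the translated coordinates. Our systems have no Bernoulli factor and do have cyclic vectors, and our argument differs in three ways. Independence comes from coprime periods. The generators are required to live on the base of a tower. Finally, an elementary Hilbert space estimate takes the place of Malykhin's theorem and gives the sharp constant. The construction also uses two classical devices: periodic approximation by towers of coprime heights~\cite{KS,Ka}, and Feldman's use of long repetitions to keep words apart in the $\bar f$-metric~\cite{Fel}.

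Here is an outline. At stage $n$ there are $r_n$ towers of pairwise coprime heights. Each tower of the next stage contains one very long run of each of them, in an order that we are free to choose. The oscillating parts of different runs occupy essentially disjoint sets of frequencies, and moving a run changes only the phase of its Fourier transform. Hence all choices of orders give the same spectrum. If the new towers all use one order, they merge into a single tower and the rank is one. If they use $d$ unrelated orders equally often, then orbit segments that follow different orders are nearly orthogonal, and a tall tower captures at most about $1/d$ of the energy of a test function.

\section{Preliminaries}\label{sec:prelim}

\subsection{Independent random variables}\label{ss:independent}
Independence enters in two places. The first is the Chinese remainder theorem.

\begin{lemma}\label{lem:crt}
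Let $a,b\colon\Z\to[-1,1]$ be periodic sequences of mean zero whose periods $h,h'$ are coprime and divide $Q$. Then $\bigl|\sum_{k\in I}a(k)b(k)\bigr|\le Q$ for every finite interval $I\subset\Z$.
\end{lemma}

\begin{proof}
If $k$ is uniformly distributed on an interval of length $Q$, then its residues modulo $h$ and $h'$ are independent and uniform. So $a(k)$ and $b(k)$ are independent and centered, and the sum over that interval vanishes. Removing such intervals from $I$ leaves fewer than $Q$ terms.
\end{proof}

The second is the usual first-moment bound for monotone subsequences of a random permutation; see~\cite{Ha}. An \emph{ordering} of $\{1,\dots,r\}$ is a word in which each of these letters occurs exactly once.

\begin{lemma}\label{lem:orderings}
If $r\ge16$ is a perfect square, then there are $4r$ orderings of $\{1,\dots,r\}$ no two of which have a common subsequence of length $4\sqrt r$.
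\end{lemma}

\begin{proof}
Choose the orderings independently and uniformly, and put $k=4\sqrt r$. A given set of $k$ letters is arranged in the same way by two given orderings with probability $1/k!$. Hence a given pair fails with probability at most
\[
 \binom rk\frac1{k!}\le\Bigl(\frac{e^2r}{k^2}\Bigr)^k<2^{-k}.
\]
The number of pairs is less than $8r^2\le2^k$.
\end{proof}

\subsection{Towers and orbit spans}\label{ss:towers}
Consider a tower with base $B$ and height $H$. For $f_1,\dots,f_m\in L^2(X)$ vanishing outside $B$, let
\begin{equation}\label{eq:span}
 G_H(f_1,\dots,f_m):=\spann\{U^kf_s:0\le k<H,\ 1\le s\le m\}.
\end{equation}
The span of the indicators of the levels is $G_H(\one_B)$. The next lemma says that few generators cannot approximate a function whose orbit segments are mostly orthogonal to one another.

\begin{lemma}\label{lem:count}
Let $\xi\colon X\to[-1,1]$ and $B_0\subseteq B$ be measurable, and put
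\[
 K(y,y')=\sum_{k=0}^{H-1}\xi(S^ky)\,\xi(S^ky'),
 \qquad
 \kappa=\sup_{y\in B_0}\int_{B_0}|K(y,y')|\,d\mu(y').
\]
The orthogonal projection $P$ onto $G_H(f_1,\dots,f_m)$ satisfies
\[
 \|P\xi\|_2\le\sqrt{m\kappa}+\sqrt{H\mu(B\setminus B_0)}.
\]
\end{lemma}

\begin{proof}
We may assume that the $f_s$ are orthonormal. The functions $U^kf_s$ in \eqref{eq:span} are then orthonormal too. Let $\xi_0$ and $\xi_1$ be the restrictions of $\xi$ to the parts of the tower above $B_0$ and above $B\setminus B_0$. Then $P\xi=P\xi_0+P\xi_1$ and $\|\xi_1\|_2^2\le H\mu(B\setminus B_0)$. For each $s$,
\[
 \sum_{k=0}^{H-1}|\langle\xi_0,U^kf_s\rangle|^2
 =\int_{B_0}\int_{B_0}K(y,y')\overline{f_s(y)}f_s(y')\,d\mu(y)\,d\mu(y')\le\kappa,
\]
because $K$ is symmetric and $2|f_s(y)f_s(y')|\le|f_s(y)|^2+|f_s(y')|^2$. Summing over $s$ gives $\|P\xi_0\|_2^2\le m\kappa$.
\end{proof}

\begin{lemma}\label{lem:tall}
If $(\tau_l)$ is fine and $\mu([\tau_l])$ is bounded away from zero, then the heights of the $\tau_l$ tend to infinity.
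\end{lemma}

\begin{proof}
Identify $X$ with $[0,1)$ and take $f(x)=x$ in \eqref{eq:fine}. For every measurable set $B$ and every constant $c$ we have $\int_B|x-c|^2\,dx\ge\mu(B)^3/12$. Hence the measures of the bases tend to zero.
\end{proof}

\subsection{Loosely Bernoulli automorphisms}\label{ss:lb}
For words $u,v$ of length $H$ whose longest common subsequence has length $\ell$, put $\bar f(u,v)=1-\ell/H$. The \emph{$H$-name} of $x$ for a finite partition lists the atoms containing $x,Sx,\dots,S^{H-1}x$. We use the following standard facts~\cite{Fel,ORW}.

\begin{theorem}\label{thm:lb}
An ergodic automorphism of zero entropy is loosely Bernoulli if and only if, for every finite partition, every $\varepsilon>0$ and all sufficiently large $H$, there is a set of measure greater than $1-\varepsilon$ on which any two $H$-names are at $\bar f$-distance less than $\varepsilon$. Being loosely Bernoulli is invariant under Kakutani equivalence, and ergodic automorphisms of finite rank are loosely Bernoulli.
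\end{theorem}

Recall also that $S$ is \emph{rigid} if $U^{q_n}\to I$ strongly for some $q_n\to\infty$. Rigid automorphisms have zero entropy.

\section{A family of systems with one spectrum}\label{sec:spectrum}

\subsection{The construction}\label{ss:construction}
For $n\ge1$ and $1\le i\le r_n$, where $r_n=4^{n+6}$, put $s_{n,i}=1+i\,r_n!$. Starting from $h_{1,i}=s_{1,i}$, define
\begin{equation}\label{eq:parameters}
 Q_n=\prod_{i=1}^{r_n}h_{n,i},\qquad
 L_n=Q_n^{10}\,r_{n+1}!,\qquad
 h_{n+1,j}=r_nL_n+s_{n+1,j}.
\end{equation}
Every $h_{n,i}$ is congruent to $1$ modulo $r_n!$. For $i\ne j$, the difference $h_{n,i}-h_{n,j}=(i-j)r_n!$ has no prime factor larger than $r_n$. Therefore $h_{n,1},\dots,h_{n,r_n}$ are odd and pairwise coprime. We also have
\begin{equation}\label{eq:growth}
 Q_n\ge2^{r_n},\qquad Q_{n+1}\ge r_nL_n\ge Q_n^{10},\qquad
 1-8Q_n^{-10}\le\frac{r_nL_n}{h_{n+1,j}}\le1.
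\end{equation}
Define $a_n>0$ by
\begin{equation}\label{eq:masses}
 a_n=a_{n+1}\sum_{j=1}^{r_{n+1}}\frac{L_n}{h_{n+1,j}},
 \qquad \lim_{n\to\infty}r_na_n=1.
\end{equation}
The normalization is possible because, by \eqref{eq:growth}, the recursion makes $r_na_n$ increase to a finite limit.

Now choose, for every $n\ge1$ and $1\le j\le r_{n+1}$, an arbitrary ordering $\pi_{n,j}$ of $\{1,\dots,r_n\}$. We build an automorphism by cutting and stacking intervals. At stage $n$ there are $r_n$ disjoint towers $\tau_{n,i}$, where $\tau_{n,i}$ has height $h_{n,i}$ and measure $a_n\le1/r_n$. Let $X_n$ be their union.

To pass to stage $n+1$, cut $\tau_{n,i}$ into subcolumns, taking $L_n/h_{n,i}$ subcolumns of width $a_{n+1}/h_{n+1,j}$ for each $j$. By \eqref{eq:masses}, this uses up $\tau_{n,i}$ exactly. Stack the subcolumns assigned to $j$ into one column of height $L_n$, which we call an \emph{$n$-run of type $i$}. To form $\tau_{n+1,j}$, stack the $r_n$ runs assigned to $j$ so that their types appear in the order $\pi_{n,j}$, and add $s_{n+1,j}$ spacer levels on top.

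In the limit we obtain an automorphism $S$ of $X=[0,1)$ with Lebesgue measure. The sets $X_n$ increase to $X$, and the $n$-runs partition $X_n$. A function that vanishes outside $X_n$ and is constant on the levels of stage $n$ will be called an \emph{$n$-step function}. These functions form an increasing sequence of spaces whose union is dense in $L^2(X)$.

\subsection{Approximate eigenfunctions}\label{ss:eigen}
Let $\cH_n$ be the space of $n$-step functions having integral zero over each $[\tau_{n,i}]$. Write $L^2_0(X)$ for the functions of integral zero in $L^2(X)$.

\begin{lemma}\label{lem:dense}
The spaces $\cH_n$ increase, and their union is dense in $L^2_0(X)$.
\end{lemma}

\begin{proof}
Let $f$ be an $n$-step function. The sum of its values along an $n$-run of type $i$ is $(L_n/a_n)\int_{[\tau_{n,i}]}f\,d\mu$. So the sum along any $\tau_{n+1,j}$ is $(L_n/a_n)\int_Xf\,d\mu$. Hence $\cH_{n+1}$ contains all $n$-step functions of integral zero, and both assertions follow.
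\end{proof}

Let $\Omega_n$ be the set of $\omega\ne1$ such that $\omega^{h_{n,i}}=1$ for some $i$. By coprimality, $\omega$ determines $i$. With $B_{n,i}$ the base of $\tau_{n,i}$, put
\[
 e_{n,\omega}=a_n^{-1/2}\sum_{k=0}^{h_{n,i}-1}\omega^{-k}\,\one_{S^kB_{n,i}}.
\]
These functions form an orthonormal basis of $\cH_n$. The elements of $\Omega_n$ are $Q_n$-th roots of unity, so
\begin{equation}\label{eq:separation}
 |\Omega_n|\le Q_n,\qquad |\omega-\omega'|\ge4/Q_n\quad\text{for distinct }\omega,\omega'\in\Omega_n.
\end{equation}
Define a unitary operator $D_n$ on $\cH_n$ by $D_ne_{n,\omega}=\omega e_{n,\omega}$.

\begin{lemma}\label{lem:approx}
For $\omega\in\Omega_n$ and $f\in\cH_n$,
\[
 \|Ue_{n,\omega}-\omega e_{n,\omega}\|_2\le Q_n^{-5},
 \qquad
 \|Uf-D_nf\|_2\le Q_n^{-4}\|f\|_2.
\]
Moreover, $S$ is rigid and weakly mixing.
\end{lemma}

\begin{proof}
Write $B=B_{n,i}$ and $h=h_{n,i}$. Then
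\[
 Ue_{n,\omega}-\omega e_{n,\omega}=\omega\,a_n^{-1/2}(\one_{S^hB}-\one_B).
\]
The map $S^h$ sends the base of each subcolumn of $\tau_{n,i}$ into $B$, unless that subcolumn is the last one in its run. Hence $\mu(S^hB\,\triangle\,B)\le2(h/L_n)\mu(B)=2a_n/L_n$. Since $2/L_n\le Q_n^{-10}$, the first inequality holds. The second follows from the Cauchy--Schwarz inequality and \eqref{eq:separation}.

Since $\omega^{Q_n}=1$, we get $\|U^{Q_n}e_{n,\omega}-e_{n,\omega}\|_2\le Q_n^{-4}$. So $U^{Q_n}-I$ has norm at most $Q_n^{-3}$ on $\cH_n$, and $S$ is rigid by Lemma~\ref{lem:dense}.

Suppose that $U\varphi=\zeta\varphi$ for a unit vector $\varphi\in L^2_0(X)$. Then $|\zeta-\omega|\,|\langle\varphi,e_{n,\omega}\rangle|\le Q_n^{-5}$. By \eqref{eq:separation}, we have $|\langle\varphi,e_{n,\omega}\rangle|\le Q_n^{-4}$ for all $\omega\in\Omega_n$ with at most one exception. The projection of $\varphi$ onto $\cH_n$ is therefore within $Q_n^{-3}$ of a function supported on one tower of stage $n$. These projections converge to $\varphi$, while the measures of the towers tend to zero. This forces $\varphi=0$, a contradiction.
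\end{proof}

\begin{proposition}\label{prop:spectrum}
Any two choices of the orderings $(\pi_{n,j})$ give spectrally isomorphic automorphisms.
\end{proposition}

\begin{proof}
Mark the objects of the second system with a prime. The parameters in \eqref{eq:parameters} and \eqref{eq:masses} and the sets $\Omega_n$ are the same for both systems.

Let $\omega\in\Omega_n$ belong to $\tau_{n,i}$, and let $\theta\in\Omega_{n+1}$ belong to $\tau_{n+1,j}$. These two towers meet in a single $n$-run. If it starts at level $t$ of $\tau_{n+1,j}$, then
\[
 \langle e_{n,\omega},e_{n+1,\theta}\rangle
 =\frac{\theta^{t}}{h_{n+1,j}}\Bigl(\frac{a_{n+1}}{a_n}\Bigr)^{1/2}
 \sum_{k=0}^{L_n-1}(\theta/\omega)^k.
\]
Only $t$ depends on the orderings. Consequently
\begin{equation}\label{eq:moduli}
 |\langle e_{n,\omega},e_{n+1,\theta}\rangle|
 =|\langle e'_{n,\omega},e'_{n+1,\theta}\rangle|.
\end{equation}

For $\omega\in\Omega_n$ put $I_\omega=\{\theta\in\Omega_{n+1}:|\theta-\omega|<2/Q_n\}$. These sets are disjoint by \eqref{eq:separation}. Lemma~\ref{lem:approx} and \eqref{eq:growth} give
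\[
 \|(D_{n+1}-\omega)e_{n,\omega}\|_2\le Q_{n+1}^{-4}+Q_n^{-5}\le2Q_n^{-5}.
\]
Expanding $e_{n,\omega}\in\cH_{n+1}$ in the eigenbasis of $D_{n+1}$, we obtain
\begin{equation}\label{eq:tail}
 \Bigl(\sum_{\theta\notin I_\omega}|\langle e_{n,\omega},e_{n+1,\theta}\rangle|^2\Bigr)^{1/2}\le Q_n^{-4}.
\end{equation}
The same bound holds in the second system.

We define unitary operators $V_n\colon\cH_n\to\cH'_n$ by $V_ne_{n,\omega}=c_{n,\omega}e'_{n,\omega}$, with unimodular constants chosen inductively. Take $c_{1,\omega}=1$. By \eqref{eq:moduli} and the disjointness of the sets $I_\omega$, we can choose the $c_{n+1,\theta}$ so that
\[
 c_{n+1,\theta}\langle e_{n,\omega},e_{n+1,\theta}\rangle
 =c_{n,\omega}\langle e'_{n,\omega},e'_{n+1,\theta}\rangle
 \qquad(\omega\in\Omega_n,\ \theta\in I_\omega).
\]
Then $V_{n+1}e_{n,\omega}$ and $V_ne_{n,\omega}$ have the same coefficient at $e'_{n+1,\theta}$ for all $\theta\in I_\omega$. By \eqref{eq:tail} they differ by at most $2Q_n^{-4}$ in norm. Hence
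\[
 \|(V_{n+1}-V_n)|_{\cH_n}\|\le2Q_n^{-3}.
\]
These bounds are summable. So the $V_n$ converge pointwise on $\bigcup_n\cH_n$, and the limit extends to an isometry $V\colon L^2_0(X)\to L^2_0(X')$ with $\|(V-V_n)|_{\cH_n}\|\to0$. Since $V_n\cH_n=\cH'_n$, the range of $V$ is dense, and $V$ is unitary.

Finally, $V_nD_n=D'_nV_n$. For $f\in\bigcup_n\cH_n$, Lemma~\ref{lem:approx} therefore gives
\[
 VUf=\lim_nVD_nf=\lim_nV_nD_nf=\lim_nD'_nV_nf=\lim_nU'V_nf=U'Vf.
\]
Extend $V$ by the identity on the constants.
\end{proof}

\section{A F\o lner estimate for tall towers}\label{sec:folner}

We now specify the orderings. Since $r_{n+1}=4r_n$, Lemma~\ref{lem:orderings} provides orderings $\sigma_{n,1},\dots,\sigma_{n,r_{n+1}}$ of $\{1,\dots,r_n\}$, no two of which have a common subsequence of length $4\sqrt{r_n}$. Given $\beta\in[0,1]$, put
\begin{equation}\label{eq:classes}
 b_n=\max\{1,\lceil\beta r_{n+1}\rceil\},
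 \qquad
 \pi_{n,j}=\sigma_{n,\lceil j/b_n\rceil},
\end{equation}
and let $S_\beta$ be the resulting automorphism. Towers $\tau_{n+1,j}$ with the same value of $\lceil j/b_n\rceil$ form a \emph{class}. Each class has total measure at most $\beta+1/r_{n+1}$.

\begin{proposition}\label{prop:folner}
Let $S=S_\beta$, let $\xi\in\bigcup_n\cH_n$ take values in $[-1,1]$, and let $\varepsilon>0$. There is $H_0$ with the following property. If $B$ is the base of a tower of height $H\ge H_0$, if $f_1,\dots,f_m\in L^2(X)$ vanish outside $B$, and if $P$ is the orthogonal projection onto $G_H(f_1,\dots,f_m)$, then
\[
 \|P\xi\|_2^2\le m(\beta+\varepsilon).
\]
\end{proposition}

\begin{proof}
Choose $n$ with $Q_n^2\le H<Q_{n+1}^2$. Then $n\to\infty$ as $H\to\infty$, so we may assume that $\xi\in\cH_n$. All $o(1)$ terms below refer to this limit and are uniform in $B$, $m$ and the $f_s$.

The \emph{segment} of $y$ is $y,Sy,\dots,S^{H-1}y$. Let $B_0$ be the set of $y\in B$ whose segment occupies consecutive levels of a single $(n+1)$-run. If $y\in B\setminus B_0$, then every point of its segment lies outside $X_{n+1}$ or in the first or last $H$ levels of an $(n+1)$-run. The sets $S^kB$, $0\le k<H$, are disjoint, so
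\begin{equation}\label{eq:bad}
 H\mu(B\setminus B_0)\le\mu(X\setminus X_{n+1})+2H/L_{n+1}=o(1).
\end{equation}
The segment of a point $y\in B_0$ passes cyclically through one tower of stage $n+1$. We call the class of that tower the class of $y$.

For $y,y'\in B_0$, let $N(y,y')$ be the number of $k\in[0,H)$ for which $S^ky$ and $S^ky'$ lie in the same tower of stage $n$. A segment makes at most $H/L_n+2$ complete or partial passes through $n$-runs. Two families of disjoint intervals, with $p$ and $q$ members, have at most $p+q$ nonempty intersections. Hence the times at which both segments lie in $X_n$ split into at most $2(H/L_n+2)$ intervals, on each of which each segment climbs one $n$-run. At all other times $\xi(S^ky)\xi(S^ky')=0$.

Along an $n$-run of type $i$, the values of $\xi$ are periodic with period $h_{n,i}$ and mean zero. So Lemma~\ref{lem:crt} applies to each interval on which the two types differ. The kernel of Lemma~\ref{lem:count} thus satisfies
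\begin{equation}\label{eq:kernel}
 |K(y,y')|\le N(y,y')+2\Bigl(\frac H{L_n}+2\Bigr)Q_n\le N(y,y')+\frac{6H}{Q_n}.
\end{equation}
We claim that, uniformly in $y\in B_0$,
\begin{equation}\label{eq:coincidences}
 \int_{B_0}N(y,y')\,d\mu(y')\le\beta+o(1).
\end{equation}

Suppose first that $H\le r_n^{3/4}L_n$. Let $A$ be the union of the towers of stage $n$ that the segment of $y$ visits. There are at most $r_n^{3/4}+2$ of them, so
\[
 \int_{B_0}N(y,y')\,d\mu(y')\le\sum_{k=0}^{H-1}\mu(A\cap S^kB)\le\mu(A)\le3r_n^{-1/4}.
\]

Suppose now that $H>r_n^{3/4}L_n$. Let $B_y$ be the set of points of $B_0$ having the same class as $y$. Their segments stay in the towers of that class, so
\[
 \int_{B_y}N(y,y')\,d\mu(y')\le H\mu(B_y)\le\beta+1/r_{n+1}.
\]
Let $y'\in B_0\setminus B_y$. Split $[0,H)$ into at most $2(H/(r_nL_n)+2)$ intervals, during each of which neither segment returns from the top of its $(n+1)$-st stage tower to the base. Fix one such interval. The types $i$ for which both segments are simultaneously in $\tau_{n,i}$, listed in order of time, form a common subsequence of two distinct orderings $\sigma_{n,c}$. There are at most $4\sqrt{r_n}$ such types, and each accounts for at most $L_n$ times. Therefore
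\[
 N(y,y')\le8\sqrt{r_n}\,L_n\Bigl(\frac H{r_nL_n}+2\Bigr)\le24\,r_n^{-1/4}H.
\]
Since $H\mu(B)\le1$, this proves \eqref{eq:coincidences}.

By \eqref{eq:kernel} and \eqref{eq:coincidences}, the constant in Lemma~\ref{lem:count} satisfies $\kappa\le\beta+o(1)$. Together with \eqref{eq:bad}, that lemma gives $\|P\xi\|_2\le\sqrt m\,(\sqrt\beta+o(1))$.
\end{proof}

\begin{remark}\label{rem:cyclic}
For $\beta=0$, the proposition says that a bounded number of generators supported on the base of a tall tower capture almost none of $\xi$ within that tower. Nevertheless $S_0$ has simple spectrum, so one unrestricted orbit has dense span in $L^2$ and in $L^1$.
\end{remark}

\section{Proof of the main theorem}\label{sec:proof}

To treat $S_0$ we need a version of the coincidence count that allows insertions and deletions. Give the label $i$ to $[\tau_{1,i}]$ and the label $0$ to $X\setminus X_1$. Let $W_{n,i}$ be the word of labels read along $\tau_{n,i}$, and let $W_{n,i}^\infty$ be its periodic extension. A \emph{subword} consists of consecutive letters. For words $u,v$, let $M(u,v)$ be the greatest length of a common subsequence that does not use the letter $0$.

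\begin{lemma}\label{lem:matching}
Let $\beta=0$. If $i\ne j$ and $u,v$ are finite subwords of $W_{n,i}^\infty$ and $W_{n,j}^\infty$ respectively, then
\[
 M(u,v)\le\tfrac18(|u|+|v|)+Q_n.
\]
\end{lemma}

\begin{proof}
We prove by induction that the bound holds with $\frac18$ replaced by
\[
 \delta_n=\sum_{k=1}^{n-1}\Bigl(\frac4{\sqrt{r_k}}+\frac{Q_k}{L_k}\Bigr)\le\frac1{16}+\frac1{16}.
\]
For $n=1$ the two words have no letter in common.

Let $u,v$ be subwords of $W_{n+1,i}^\infty$ and $W_{n+1,j}^\infty$, where $i\ne j$. Put $t=|u|+|v|$, and fix an order-preserving matching of nonzero letters that realizes $M(u,v)$. The $n$-runs cut out at most $t/L_n+4$ pieces of $u$ and $v$ in total, and these pieces contain all the nonzero letters. Say that a piece of $u$ and a piece of $v$ are \emph{linked} if a letter of one is matched to a letter of the other. Since the matching preserves order, there are at most $t/L_n+4$ linked pairs. For each linked pair, take the shortest subwords of the two pieces that contain all letters matched between them. The subwords belonging to different pairs are disjoint, both in $u$ and in $v$.

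Apply the induction hypothesis to these subwords whenever the two pieces have different types. Such pairs account for at most
\[
 \delta_nt+(t/L_n+4)Q_n
\]
matches in total.

A linked pair of pieces of equal type accounts for at most $L_n$ matches. To count these pairs, cut $u$ and $v$ into complete or partial copies of $W_{n+1,i}$ and $W_{n+1,j}$. At most $t/(r_nL_n)+4$ pairs of copies are linked. Within one pair of copies, the types of the linked pieces of equal type form a common subsequence of $\sigma_{n,i}$ and $\sigma_{n,j}$, so there are at most $4\sqrt{r_n}$ of them. Altogether,
\begin{align*}
 M(u,v)&\le\delta_nt+\Bigl(\frac t{L_n}+4\Bigr)Q_n+4\sqrt{r_n}\,L_n\Bigl(\frac t{r_nL_n}+4\Bigr)\\
 &=\delta_{n+1}t+4Q_n+16\sqrt{r_n}\,L_n.
\end{align*}
Since $\sqrt{r_n}\ge128$, the last two terms add up to at most $r_nL_n\le Q_{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
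The automorphisms $S_\beta$ are weakly mixing and rigid by Lemma~\ref{lem:approx}. They are spectrally isomorphic by Proposition~\ref{prop:spectrum}.

We first construct fine sequences, assuming $\beta>0$. Merge the towers of one class at stage $n+1$: take the union of their bases as the base of a tower of height $r_nL_n$. All towers of the class use the same ordering, so each level of the merged tower lies in a single level of stage $n$. Since step functions are dense, any sequence of merged towers with $n\to\infty$ is fine. For each $n$ the merged towers partition $X_n$, and their number is $\lceil r_{n+1}/b_n\rceil\le\lceil1/\beta\rceil$. By \eqref{eq:growth}, the first of them has measure $(1+o(1))b_na_{n+1}$, which tends to $\beta$. Thus
\begin{equation}\label{eq:easy}
 \rk(S_\beta)\le\lceil1/\beta\rceil,\qquad\lr(S_\beta)\ge\beta.
\end{equation}
For $\beta=0$ these inequalities are trivial.

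Conversely, let $(\tau_l)$ be a fine sequence for $S_\beta$ with $\mu([\tau_l])\to b>0$. Its heights tend to infinity by Lemma~\ref{lem:tall}. Fix $\eta>0$. Let $\xi$ be the $n$-step function with values $1,-1,\dots,1,-1,0$ along each tower of stage $n$. Then $\xi\in\cH_n$, and we fix $n$ so large that $\|\xi\|_2^2>1-\eta$. Let $P_l$ be the orthogonal projection onto $E(\tau_l)$. By \eqref{eq:fine},
\[
 \|P_l\xi\|_2^2=\|\xi\one_{[\tau_l]}\|_2^2-o(1)\ge b-\eta-o(1).
\]
Proposition~\ref{prop:folner} with $m=1$ gives $\|P_l\xi\|_2^2\le\beta+o(1)$. As $\eta$ is arbitrary, $b\le\beta$. Hence $\lr(S_\beta)\le\beta$ and $\rk(S_\beta)\ge1/\beta$, so both inequalities in \eqref{eq:easy} are equalities.

It remains to show that $S_0$ is not loosely Bernoulli. Use the partition given by the labels, and take $H=Q_n^2$. Let $Y_n$ be the set of points whose segment of length $H$ occupies consecutive levels of one $n$-run. Then $\mu(Y_n)\ge\mu(X_n)-H/L_n\to1$. The $H$-name of a point of $Y_n\cap[\tau_{n,i}]$ is a subword of $W_{n,i}^\infty$ whose length is a multiple of the period. By \eqref{eq:growth}, the proportion of zeros in it is at most $\sum_k8Q_k^{-10}\le\frac1{16}$. If two points of $Y_n$ lie in different towers of stage $n$, Lemma~\ref{lem:matching} shows that every common subsequence of their $H$-names has length at most
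\[
 \frac H4+Q_n+\frac H{16}\le\frac H2.
\]
So these names are at $\bar f$-distance at least $\frac12$. Each tower of stage $n$ has measure at most $1/r_n$, so for large $n$ every set of measure greater than $\frac12$ contains two such points. Being rigid, $S_0$ has zero entropy, and Theorem~\ref{thm:lb} shows that it is not loosely Bernoulli.
\end{proof}

\begin{corollary}\label{cor:kakutani}
There is a weakly mixing automorphism that is spectrally isomorphic to a rank-one automorphism but is not Kakutani equivalent to any automorphism of finite rank. None of the following properties is a spectral invariant among weakly mixing automorphisms with simple spectrum: having rank $d$, for any fixed $d\in\{1,2,\dots,\infty\}$; having positive local rank; being loosely Bernoulli.
\end{corollary}

\begin{proof}
By Theorems~\ref{thm:main} and~\ref{thm:lb}, the automorphism $S_0$ has the first property. All $S_\beta$ have simple spectrum because $S_1$ does~\cite{Ba}. Every rank occurs in the family, and the last two properties hold for $S_1$ and fail for $S_0$.
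\end{proof}

\section{Towers over arbitrary finite sets}\label{sec:funny}

Proposition~\ref{prop:folner} uses the fact that the times $0,\dots,H-1$ form an interval. Suppose that towers of the form $(S^gB)_{g\in\Lambda}$ are allowed, with $\Lambda\subset\Z$ an arbitrary finite set. An automorphism has \emph{funny rank one} if it has a fine sequence of such towers whose measures tend to $1$; see~\cite{Fe85,Fe97}. This property does not distinguish our examples.

\begin{proposition}\label{prop:funny}
Every automorphism constructed in Section~\ref{ss:construction} has funny rank one.
\end{proposition}

\begin{proof}
Fix $n$. For $1\le i\le r_n$ and $0\le k<L_n$, let $p_j(i,k)$ be the position in $\tau_{n+1,j}$ of level $k$ of its $n$-run of type $i$. By the Chinese remainder theorem there is $g(i,k)\in[0,Q_{n+1})$ with
\[
 g(i,k)\equiv p_j(i,k)\pmod{h_{n+1,j}}\qquad\text{for all }j.
\]
Let $B$ be the union of the bases of the towers of stage $n+1$, with the last $Q_{n+1}$ levels of every $(n+1)$-run removed. If $y\in B$ lies in $\tau_{n+1,j}$, then $S^{g(i,k)}y$ lies in level $p_j(i,k)$ of that tower. So the sets $S^{g(i,k)}B$ are disjoint, and each lies in one level of stage $n$. Their union has measure $(1-Q_{n+1}/L_{n+1})\mu(X_n)$, which tends to $1$.
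\end{proof}

\begin{question}\label{q:funny}
Must an automorphism that is spectrally isomorphic to a rank-one automorphism have funny rank one?
\end{question}

\section{Further questions}\label{sec:further}

The frequencies in Proposition~\ref{prop:spectrum} were separated by making each run much longer than the product of all the periods. The same choice makes the systems rigid, so Theorem~\ref{thm:main} says nothing about the mixing case.

\begin{question}[Mixing systems]\label{q:mixing}
Can a mixing rank-one automorphism with singular spectrum be spectrally isomorphic to an automorphism of infinite rank?
\end{question}

Some rank-one spectra do determine the rank. Ergodic automorphisms with discrete spectrum are examples, by the Halmos--von Neumann theorem. We do not know which behavior is typical.

\begin{question}[Generic automorphisms]\label{q:generic}
For a generic automorphism in the weak topology, does every spectrally isomorphic automorphism have rank one?
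\end{question}

\end{document}
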